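\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tb}{\widetilde{b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\pd}{pd}

\begin{document}
\title{$b$-Functions of free divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the roots of the $b$-function of any free divisor lie in
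$(-2,0)$, and that for $a>0$ the multiplicity of $-1-a$ never exceeds that
of $-1+a$. In particular $-1$ is the only integer root, which solves a
problem of Castro-Jim\'enez and Ucha-Enr\'{\i}quez. This is a special case
of a divisibility relation, valid for every hypersurface, which sharpens
M.~Saito's bound for the roots. We also treat $b$-functions of several
variables, and show that the logarithmic comparison morphism of a free
divisor always has a right inverse.
\end{abstract}

\section*{Introduction}

One of the oldest identities of Bernstein--Sato type is
\begin{equation}\label{eq:quadric}
 \frac14\sum_{i=1}^{n}\frac{\partial^2}{\partial x_i^2}\,f^{s+1}
 =(s+1)\Bigl(s+\frac n2\Bigr)f^{s}\qquad (f=x_1^2+\cdots+x_n^2).
\end{equation}
For any non-zero holomorphic germ $f:(\C^n,0)\to(\C,0)$, the $b$-function
$b_f(s)$ is the monic polynomial of least degree for which
$Q(s)f^{s+1}=b_f(s)f^s$ with a differential operator $Q(s)$ depending
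polynomially on $s$. Its roots are negative rational numbers
(Kashiwara~\cite{Ka}), and $-1$ is one of them. Put
$\tb_f(s)=b_f(s)/(s+1)$, and let $-\alpha_f$ be the largest root of $\tb_f$
if there is one. M.~Saito~\cite[Theorem~0.4]{MS} proved that the roots of
$\tb_f$ belong to
\begin{equation}\label{eq:saito}
 [\,\alpha_f-n,\;-\alpha_f\,].
\end{equation}
By \eqref{eq:quadric}, the number $n$ cannot be lowered in general. We shall
show that it can be replaced by a homological invariant of the logarithmic
forms, whose value for a free divisor is $2$.

A reduced hypersurface $D$ is \emph{free} (K.~Saito~\cite{KS}) if the vector
fields tangent to $D$ form a free module. Plane curves, reflection
arrangements and discriminants of versal deformations are free, and so are
the singular sets of certain prehomogeneous vector spaces, the linear free
divisors. Does freeness force $-1$ to be the only integer root of the
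$b$-function? This problem goes back to Castro-Jim\'enez and
Ucha-Enr\'{\i}quez~\cite[Problem~3.2]{CU2}, and it has been answered under
additional hypotheses. The answer is affirmative if $D$ satisfies the
logarithmic comparison theorem (\cite{CN}; see \cite[\S3]{To}).
Granger and Schulze~\cite{GS} settled the reductive and the regular special
linear free divisors, by proving the symmetry $b_f(s)=\pm b_f(-s-2)$.
Narv\'aez Macarro~\cite{Na} proved this symmetry whenever $\cD[s]f^s$ has a
logarithmic Spencer resolution, in particular for free divisors of linear
Jacobian type. But the symmetry is false for plane curves in general, and
del Valle Rodr\'{\i}guez~\cite{dV} showed that it can fail for a linear free
divisor, contrary to a conjecture of \cite{GS}. Our first result says that
one half of it always survives, and this half solves the problem.

\begin{theorem}\label{thm:free}
Let $f:(\C^n,0)\to(\C,0)$ be a non-zero germ, not necessarily reduced, whose
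zero set is a free divisor. Then, for every $a>0$,
\[
 \operatorname{mult}_{s=-1-a}b_f(s)\le\operatorname{mult}_{s=-1+a}b_f(s).
\]
Hence, if $-\lambda$ is the largest root of $b_f$, all the roots lie in
$[\lambda-2,-\lambda]\subset(-2,0)$. In particular $-1$ is the only integer
root, and $1/f$ generates the $\cD$-module $\cO[1/f]$.
\end{theorem}

The second result concerns an arbitrary $f$. Let $D$ be its reduced zero
set, and put
\[
 \kappa(D)=\max\{p\ge0\,;\ \Ext^p_{\cO}(\Omega^p(\log D),\cO)\ne0\}.
\]
We have $\kappa(D)=0$ if $D$ is free, and $\kappa(D)+2\le n$ whenever
$n\ge2$.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro}
With $\kappa=\kappa(D)$,
\[
 \tb_f(-s-\kappa-2)\quad\text{divides}\quad
 \tb_f(s)\,\tb_f(s+1)\cdots\tb_f(s+\kappa+1).
\]
In particular the roots of $\tb_f$ belong to
$[\,\alpha_f-\kappa-2,\;-\alpha_f\,]$.
\end{theorem}

Thus \eqref{eq:saito} is recovered for $n\ge2$, and it is improved as soon
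as $\kappa(D)<n-2$. Theorem~\ref{thm:sym} gives a condition for the exact
symmetry $\tb_f(s)=\pm\tb_f(-s-c)$, where $c$ is the codimension of the
singular locus. It supplies a family of symmetries with intermediate centres,
of the kind suggested in the introduction of \cite{Na}.
Theorem~\ref{thm:several} is a version of Theorem~\ref{thm:intro} in several
variables. Finally, Theorem~\ref{thm:split} shows that one half of the
logarithmic comparison theorem also holds for every free divisor.

The idea of reflecting the roots by duality is taken from \cite{Na}, which
rests on the logarithmic duality theorems of \cite{CU1,CN}. Duality is also
used by Barlet~\cite{Bar} for isolated singularities, and by
Bath~\cite{Ba1,Ba2} under homogeneity assumptions. The hypothesis of
\cite{Na} serves to \emph{compute} the dual of $\cD[s]f^s$. We only
\emph{bound} the dual from above and from below. For this it suffices to map
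a complex of logarithmic forms to the de Rham complex of $\cD[s]f^s$, and the
map need not be a quasi-isomorphism.

Sections~\ref{sec:prelim} and~\ref{sec:ideals} collect what we need on
$b$-functions and logarithmic forms. The results in one and in several
variables are stated, with examples, in Sections~\ref{sec:one}
and~\ref{sec:several}. The two bounds for the dual are established in
Section~\ref{sec:dual}, and Sections~\ref{sec:proof} and~\ref{sec:sym}
deduce the theorems from them. Section~\ref{sec:derham} deals with the
logarithmic de Rham complex.

\bigskip\noindent
{\bf Notation}. We write $\cO=\C\{x_1,\dots,x_n\}$,
$\partial_i=\partial/\partial x_i$ and
$\cD=\cO\langle\partial_1,\dots,\partial_n\rangle$. The germs of holomorphic
$p$-forms make up $\Omega^p$, and $dx=dx_1\wedge\cdots\wedge dx_n$.
Projective dimension over $\cO$ is denoted by $\pd$. We put
$[a]_j=a(a+1)\cdots(a+j-1)$ and $[a]_0=1$.

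\section{Preliminaries}\label{sec:prelim}

Let $F=(f_1,\dots,f_l)$ be a tuple of non-zero elements of $\cO$ whose
product $f$ vanishes at the origin. Let $D$ be the reduced zero set of $f$,
and $h$ a reduced equation of $D$. For $s=(s_1,\dots,s_l)$ and $m\in\Z$ we
abbreviate $(s_1+m,\dots,s_l+m)$ to $s+m$, and similarly for points of
$\C^l$. Put
\[
 A=\cO[s],\qquad R=\cD[s].
\]
The ring $R$ is left and right Noetherian, and it is free over $A$ and over
$\cO$ on either side. An $R$-module is a left module unless we say otherwise.
With $F^{\pm s}=\prod_i f_i^{\pm s_i}$, formal differentiation makes
\[
 M=A[1/f]\,F^{s},\qquad M'=A[1/f]\,F^{-s}
\]
into $R$-modules. Both are flat over $A$. We write $F^{\pm s+m}=f^mF^{\pm s}$
and
\[
 N_m=R\,F^{s+m}\subset M.
\]
The \emph{Bernstein--Sato ideal} of $F$ is
$B_F=\{b\in\C[s]\,;\ bN_0\subset N_1\}$. When $l=1$, we write $f^s$ for
$F^s$, and $B_F$ is generated by $b_f$.

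\begin{lemma}[Kashiwara~\cite{Ka} for $l=1$; Sabbah~\cite{Sab},
Gyoja~\cite{Gy}]\label{lem:negative}
The ideal $B_F$ contains a product of linear forms $L\cdot s+\gamma$ with
$L\in\Z_{\ge0}^l\setminus\{0\}$ and $\gamma\in\Q_{>0}$.
\end{lemma}

For $l=1$ we shall use the elements
\[
 y_j=[s+1]_j\,f^{-s-1-j}\in M'\qquad(j\ge0),
\]
which satisfy
\begin{equation}\label{eq:y}
 (s+j+1)\,y_j=f\,y_{j+1},\qquad \partial_i\,y_j=-(\partial_if)\,y_{j+1}.
\end{equation}
The next lemma is a form of M.~Saito's identification of $\tb_f$ with the
microlocal $b$-function \cite{MS}. We include a direct proof.

\begin{lemma}\label{lem:reduced}
Let $l=1$, $k\ge0$ and $q\in\C[s]$. If
$q\,y_{k+1}\in Ry_0+\cdots+Ry_k$, then $\tb_f(-s-k-2)$ divides $q(s)$.
\end{lemma}

\begin{proof}
Suppose that $q\,y_{k+1}=\sum_{j=i}^kQ_j(s)y_j$ with $0\le i<k$. Divide by
$[s+1]_i$ and specialize $s$ to $-i-1$. The terms involving $y_j$ with $j>i$
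vanish, and we are left with $Q_i(-i-1)\cdot1=0$ in $\cO[1/f]$. Thus $Q_i$
lies in the left ideal generated by $s+i+1,\partial_1,\dots,\partial_n$, and
$Q_iy_i\in Ry_{i+1}$ by \eqref{eq:y}. Repeating this, we find
$q\,y_{k+1}\in Ry_k$, that is,
\[
 (s+k+1)\,q(s)\,f^{-s-k-2}\in R\,f^{-s-k-1}.
\]
Hence $(s+k+1)q(s)$ is divisible by
$b_f(-s-k-2)=-(s+k+1)\,\tb_f(-s-k-2)$.
\end{proof}

We also recall some facts from \cite[\S1]{KS}. The module $\Omega^p(\log D)$
consists of the meromorphic $p$-forms $\eta$ such that $h\eta$ and
$dh\wedge\eta$ are holomorphic. The sum $\Omega^\bullet(\log D)$ is closed
under $d$, under $\wedge$, and under contraction with a logarithmic vector
field, that is, a vector field $\delta$ with $\delta h\in h\cO$. If $D$ is
free, then $\Omega^1(\log D)$ is free and
$\Omega^p(\log D)=\bigwedge^p\Omega^1(\log D)$.

\section{Logarithmic ideals}\label{sec:ideals}

\begin{definition}
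A graded ideal $K=\bigoplus_pK^p$ of the exterior algebra $\Omega^\bullet$ is
a \emph{logarithmic ideal} for $F$ if
\[
 f\in K^0,\qquad dK\subset K,\qquad
 \frac{df_i}{f_i}\wedge K\subset K\quad(i=1,\dots,l).
\]
For such an ideal we put
$\kappa(K)=\max\{p\ge0\,;\ \Ext^p_{\cO}(K^p,\cO)\ne0\}$.
\end{definition}

The maximum exists because $\Hom_\cO(K^0,\cO)\ne0$. It is $0$ if all the
$K^p$ are free.

\begin{example}\label{ex:KD}
The algebra $\Omega^\bullet(\log D)$ contains $\Omega^\bullet$, $dh/h$ and
every $df_i/f_i$. Therefore
\[
 K_D=h\,\Omega^\bullet(\log D)
 =\{\omega\in\Omega^\bullet\,;\ dh\wedge\omega\in h\,\Omega^\bullet\}
\]
is a logarithmic ideal for $F$, and $\kappa(K_D)=\kappa(D)$. If $D$ is free,
then $\kappa(D)=0$.
\end{example}

\begin{example}\label{ex:det}
Let $\delta_1,\dots,\delta_n$ be germs of vector fields such that
$\sum_i\cO\delta_i$ is closed under the bracket. Suppose that
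$f=\det(\delta_ix_j)$ is non-zero and vanishes at the origin, and take $l=1$.
Let $\eta_1,\dots,\eta_n$ be the dual basis of meromorphic $1$-forms, and $E$
the exterior algebra which they generate over $\cO$. Then $E$ contains
$\Omega^\bullet$, and $dE\subset E$ by the bracket condition. Taking the Lie
derivative of
$\delta_1\wedge\cdots\wedge\delta_n=f\,\partial_1\wedge\cdots\wedge\partial_n$
along $\delta_i$, we get $\delta_if\in f\cO$, so that $df/f\in E$. Moreover
$fE\subset\Omega^\bullet$, because
$f\eta_{i_1}\wedge\cdots\wedge\eta_{i_p}$ is, up to sign, the contraction of
$dx$ with the remaining $\delta_j$. Hence $K=fE$ is a logarithmic ideal for
$f$, with $\kappa(K)=0$. Here $f$ need not be reduced, and $D$ need not be
free.
\end{example}

To estimate $\kappa(D)$, assume that $D$ is singular. The Jacobian ideal
$J=(h,\partial_1h,\dots,\partial_nh)$ has height $c$ with $2\le c\le n$. We
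write the Koszul complex of these $n+1$ generators as
\begin{equation}\label{eq:koszul}
 \Lambda^i=\Omega^i\oplus\Omega^{i-1},\qquad
 (\alpha,\beta)\longmapsto(dh\wedge\alpha,\ h\alpha-dh\wedge\beta).
\end{equation}

\begin{lemma}\label{lem:koszul}
{\rm(1)} For $0\le p\le c-2$, the sequence
$0\to\Lambda^0\to\cdots\to\Lambda^p\to K_D^p\to0$ is exact, where the last
map is $(\alpha,\beta)\mapsto h\alpha-dh\wedge\beta$.

{\rm(2)} Let $t=\max_i\pd H^i(\Lambda)$. Then $\pd K_D^p\le t-2$ for all $p$,
and
\[
 c-2\le\kappa(D)\le t-2\le n-2.
\]
\end{lemma}

\begin{proof}
Let $Z^i$ and $B^i$ be the cocycles and coboundaries of $\Lambda$. The second
projection is an isomorphism $Z^{p+1}\cong K^p_D$. Since $H^i(\Lambda)=0$ for
$i<c$, we obtain (1). From (1) we get $\Ext^p_\cO(K^p_D,\cO)\cong\cO/J$ for
$1\le p\le c-2$, whence $\kappa(D)\ge c-2$.

We have $2\le c\le\pd(\cO/J)\le t\le n$, and $Z^{n+1}$ is free. If
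$\pd Z^i\le t-2$, then the exact sequences
\[
 0\to B^i\to Z^i\to H^i(\Lambda)\to0,\qquad
 0\to Z^{i-1}\to\Lambda^{i-1}\to B^i\to0
\]
give $\pd B^i\le t-1$ and $\pd Z^{i-1}\le t-2$. Descending induction on $i$
finishes the proof.
\end{proof}

\section{$b$-Functions of one variable}\label{sec:one}

In this section $l=1$. Our main theorem, to be proved in
Section~\ref{sec:proof}, reads as follows.

\begin{theorem}\label{thm:main}
Let $K$ be a logarithmic ideal for $f$, and $\kappa=\kappa(K)$. Then
$\tb_f(-s-\kappa-2)$ divides $\prod_{j=0}^{\kappa+1}\tb_f(s+j)$.
\end{theorem}

Let $\mu(\beta)$ be the multiplicity of $-\beta$ as a root of $\tb_f$.
Comparing orders of vanishing at $s=\beta-\kappa-2$, we can restate the
theorem as
\begin{equation}\label{eq:mult}
 \mu(\beta)\le\sum_{j=0}^{\kappa+1}\mu(\kappa+2-\beta-j)
 \qquad\text{for all }\beta.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:free} and~\ref{thm:intro}]
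Take $K=K_D$. If $\mu(\beta)>0$, then some term on the right of
\eqref{eq:mult} is non-zero, so $\kappa+2-\beta\ge\alpha_f$. This gives
Theorem~\ref{thm:intro}.

If $D$ is free, then $\kappa=0$. For $a>0$ we obtain
$\mu(1+a)\le\mu(1-a)+\mu(-a)$, and $\mu(-a)=0$ by Lemma~\ref{lem:negative}.
This is the inequality of Theorem~\ref{thm:free}. If $-1-a$ is a root, then so
is $-1+a$, whence $a\le1-\lambda<1$. Finally, the functional equation at
$s=-m$ shows that $f^{-m}\in\cD f^{-m+1}$ for every integer $m\ge2$.
\end{proof}

\begin{example}
For $x^4+y^5$, the roots of $\tb_f$ are $-k/20$ with
\[
 k=9,\,13,\,14,\,17,\,18,\,19,\,21,\,22,\,23,\,26,\,27,\,31 .
\]
For $x^4+y^5+x^2y^3$, the value $31$ is replaced by $11$ (cf.\
Yano~\cite{Ya}). In the second case $-9/20$ and $-11/20$ have no mirror image,
while each root below $-1$ has one. So the inequality in
Theorem~\ref{thm:free} can be strict.
\end{example}

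\begin{example}
The discriminant of a versal deformation of an isolated complete intersection
singularity is free \cite[Corollary~6.13]{Lo}. Hence the roots of its
$b$-function lie in $(-2,0)$, whatever the dimension of the base and the
modality of the singularity.
\end{example}

\begin{example}
Let $G\subset GL_n(\C)$ be an algebraic group of dimension $n$ with an open
orbit in $\C^n$. For a basis $X_1,\dots,X_n$ of its Lie algebra,
$f(x)=\det(X_1x,\dots,X_nx)$ is called a prehomogeneous determinant
\cite{GS}. By Example~\ref{ex:det}, \eqref{eq:mult} holds with $\kappa=0$.
Thus all the conclusions of Theorem~\ref{thm:free} hold for every
prehomogeneous determinant, with no assumption of reductivity, regularity or
reducedness.
\end{example}

\begin{example}
Let $f=x_1^m+\cdots+x_c^m$ with $m\ge2$ and $2\le c\le n$. Then $J$ is a
complete intersection, so $\kappa(D)=c-2$ by Lemma~\ref{lem:koszul}. The
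extreme roots of $\tb_f$ are $-c/m$ and $c/m-c$. Therefore the interval in
Theorem~\ref{thm:intro} is best possible for each value of $\kappa$ between
$0$ and $n-2$.
\end{example}

Recall that an ideal is of \emph{linear type} if its symmetric algebra
coincides with its Rees algebra. The following theorem is proved in
Section~\ref{sec:sym}.

\begin{theorem}\label{thm:sym}
Let $f=h$ be reduced and singular, and let $c$ be the height of $J$. Assume
that
\begin{enumerate}
 \item[\rm(i)] $J$ is of linear type,
 \item[\rm(ii)] $\pd\Omega^p(\log D)\le p$ for all $p$, and $\kappa(D)=c-2$.
\end{enumerate}
Then $\tb_f(s)=\pm\tb_f(-s-c)$.
\end{theorem}

\begin{remark}
By Lemma~\ref{lem:koszul}, condition (ii) holds when $t=c$, that is, when $J$
is strongly Cohen--Macaulay. This is so for all ideals in the linkage class
of a complete intersection (Huneke~\cite{Hu}). For $c=2$ the theorem gives the
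symmetry of \cite{Na} for free divisors of linear Jacobian type. For $c=n$ it
gives the classical symmetry for quasi-homogeneous isolated singularities.
\end{remark}

\section{$b$-Functions of several variables}\label{sec:several}

Now $l$ is arbitrary, and $Z(B_F)\subset\C^l$ denotes the zero set of $B_F$.
For $L=(L_1,\dots,L_l)\in\Z_{\ge0}^l$ put $|L|=\sum_iL_i$.

\begin{theorem}\label{thm:several}
Let $K$ be a logarithmic ideal for $F$, and $\kappa=\kappa(K)$. There is an
integer $m\ge1$ with the following properties.
\begin{enumerate}
 \item[\rm(1)] If $b(s)\in B_F$, then
 $\prod_{j=0}^{m-1}b(-s-\kappa-2+j)\in B_F$.
 \item[\rm(2)] If $a\in Z(B_F)$, then $-a-\kappa-2+j\in Z(B_F)$ for some
 integer $j$ with $0\le j<m$.
 \item[\rm(3)] If $Z(B_F)$ contains the hyperplane $L\cdot s+\gamma=0$, where
 $L\in\Z^l_{\ge0}\setminus\{0\}$, then it contains the hyperplane
 $L\cdot s+\nu|L|-\gamma=0$ for some integer $\nu\le\kappa+2$. In particular
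 $0<\gamma<(\kappa+2)|L|$.
\end{enumerate}
\end{theorem}

Assertion (2) applies to components of any codimension. When $D$ is free,
(3) gives $0<\gamma<2|L|$. For free divisors which are strongly
Euler-homogeneous and Saito-holonomic, symmetries in several variables were
found by Bath~\cite{Ba1}. For arbitrary tuples of regular functions, Guo and
Xiang~\cite{GX} derived from \eqref{eq:saito} an upper bound for $\gamma$ in
terms of $n$.

\begin{example}
For $F=(x,y,x+y)$, the ideal $B_F$ is generated by
\[
 (s_1+1)(s_2+1)(s_3+1)\prod_{\gamma=2}^{4}(s_1+s_2+s_3+\gamma)
\]
(see Maisonobe~\cite{Ma}). Here $\kappa(D)=0$, and $\nu=2$ works for each
factor.
\end{example}

\section{Estimates for the dual module}\label{sec:dual}

By a \emph{dg module} we mean a graded $\Omega^\bullet[s]$-module
$C=\bigoplus_{p\ge0}C^p$, with $C^p=0$ for large $p$, together with a
$\C[s]$-linear differential $d$ of degree $1$ satisfying the graded Leibniz
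rule. The de Rham complex $\DR(P)=\Omega^\bullet\otimes_\cO P$ of an
$R$-module $P$ is an example. For a dg module $C$ and an $R$-module $P$, the
formula
\begin{equation}\label{eq:d}
 d(\omega\otimes y)=d\omega\otimes y
 +\sum_{i=1}^n(dx_i\wedge\omega)\otimes\partial_iy
\end{equation}
makes $C\otimes_AP$ a complex. Take a free resolution $P_\bullet\to P$ over
$R$, and define
\[
 T(C,P)=H^0(C\otimes_AP_\bullet).
\]
Here we use the total complex, in which $C^p\otimes_AP_i$ has degree $p-i$.
This is a functor of $C$ and of $P$. Since $P_\bullet$ is also a free
resolution over $A$, it has the following properties; the last two follow by
filtering according to $p$.
\begin{enumerate}
 \item[(T1)] A short exact sequence $0\to C_1\to C_2\to C_3\to0$ of dg
 modules gives an exact sequence $T(C_1,P)\to T(C_2,P)\to T(C_3,P)$.
 \item[(T2)] If $\Tor^A_p(C^p,P)=0$ for all $p\ge0$, then $T(C,P)=0$.
 \item[(T3)] If $P$ is flat over $A$, or if all the $C^p$ are, then the
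 augmentation identifies $T(C,P)$ with
 $H^0(C\otimes_AP)\subset C^0\otimes_AP$.
\end{enumerate}

Call a dg submodule $C\subset\DR(M)$ \emph{full} if it contains $F^{s+m}$ for
some $m$. Then $C[1/f]=\DR(M)$. Cancelling $F^s$ against $F^{-s}$, we see
that $C\otimes_AM'$ is the complex $\Omega^\bullet[s,1/f]$ with its usual
differential. By (T3), the constant function $1$ defines a class
\[
 1_C\in T(C,M').
\]

\begin{definition}
Let $C$ be full. A homomorphism of $R$-modules $\psi:M'\to P$ \emph{kills}
$C$ if $\psi_*(1_C)=0$ in $T(C,P)$. The \emph{dual module}
$C^\vee\subset M'$ is the intersection of the kernels of all the
homomorphisms which kill $C$. We write $N_m^\vee$ for $\DR(N_m)^\vee$.
\end{definition}

The module $N_m^\vee$ plays the part of the dual $\Ext^n_R(N_m,R)$ used in
\cite{Na}. We shall need only the definition above.

\begin{lemma}\label{lem:reverse}
Let $C_1,C_2$ be full, and let $g\in\C[s]$ satisfy $gC_1\subset C_2$. Then
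$gC_2^\vee\subset C_1^\vee$.
\end{lemma}

\begin{proof}
The morphism $g:C_1\to C_2$ sends $1_{C_1}$ to $g\cdot1_{C_2}$. If $\psi$
kills $C_1$, it follows that
$(g\psi)_*(1_{C_2})=\psi_*(g\cdot1_{C_2})=0$. Thus $g\psi$ kills $C_2$, and
$\psi(gC_2^\vee)=0$.
\end{proof}

We first bound the dual from below.

\begin{lemma}\label{lem:lower}
There is an integer $e\ge0$ such that $F^{-s+e-m}\in N_m^\vee$ for all
$m\in\Z$.
\end{lemma}

\begin{proof}
The substitution $\tau:s\mapsto s+1$ defines compatible automorphisms of $R$,
$M$ and $M'$. It sends $N_m$ to $N_{m+1}$ and fixes $1\in M\otimes_AM'$.
Therefore
\begin{equation}\label{eq:shift}
 N_m^\vee=\tau^m(N_0^\vee),
\end{equation}
and we may assume that $m=0$.

Consider the complex of right $R$-modules $E=\DR(N_0)\otimes_AR$, which lives
in degrees $0,\dots,n$. If $R$ is filtered by the order of operators, the
associated graded complex is the Koszul complex of $\xi_1,\dots,\xi_n$ on
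$N_0[\xi_1,\dots,\xi_n]$. Hence $E$ is exact in degrees $<n$, and $H^n(E)$ is
$N_0$, with $\partial_i$ acting on the right as $-\partial_i$. In particular
$H^n(E)$ is generated by the class of $F^sdx\otimes1$.

Choose a resolution $\cdots\to G^{n-1}\to G^n$ of $H^n(E)$ by finitely
generated free right $R$-modules, and a chain map $v:G\to E$ which lifts the
identity of $H^n(E)$. It is a quasi-isomorphism. For every $P$ we obtain
quasi-isomorphisms
\[
 G\otimes_RP\longleftarrow G\otimes_RP_\bullet\longrightarrow
 E\otimes_RP_\bullet=\DR(N_0)\otimes_AP_\bullet ,
\]
so that $T(\DR(N_0),P)\cong H^0(G\otimes_RP)$, naturally in $P$.

Now $E^0=N_0\otimes_AR$ is contained in $M\otimes_AR$, which is the
increasing union of the free right $R$-modules $F^{s-e}\otimes R$ of rank
one. As $G^0$ is finitely generated, there are $e\ge0$ and a homomorphism
$\varphi:G^0\to R$ of right modules with
\[
 v(z)=F^{s-e}\otimes\varphi(z)\qquad(z\in G^0).
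\]
Because $E^{-1}=0$, the map $\varphi$ vanishes on the image of $G^{-1}$. It
therefore induces maps
\[
 \varphi_P:T(\DR(N_0),P)\cong H^0(G\otimes_RP)\longrightarrow P,
\]
natural in $P$. Let $z\in G^0\otimes_RM'$ represent $1_{\DR(N_0)}$. Its image
under $v\otimes\mathrm{id}$ in $N_0\otimes_AM'=M\otimes_AM'$ is $1$, and it is
also $F^{s-e}\otimes\varphi_{M'}(z)$. Hence
$\varphi_{M'}(1_{\DR(N_0)})=F^{-s+e}$. If $\psi:M'\to P$ kills $\DR(N_0)$,
naturality gives $\psi(F^{-s+e})=\varphi_P(0)=0$.
\end{proof}

The bound from above comes from a logarithmic ideal $K$. Since
\[
 d(\omega F^s)=\Bigl(d\omega+\sum_is_i\frac{df_i}{f_i}\wedge\omega\Bigr)F^s,
\]
the module $C_K=K[s]F^s$ is a full dg submodule of $\DR(N_0)$.

\begin{lemma}\label{lem:upper}
Let $\kappa=\kappa(K)$, and let $U_0\subset\cdots\subset U_\kappa$ be
$A$-submodules of $M'$, each free over $\cO$. Suppose that $F^{-s-1}\in U_0$,
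and that $\partial_iU_p\subset U_{p+1}$ for all $i$ and all $p<\kappa$. Then
\[
 N_0^\vee\subset C_K^\vee\subset R\,U_\kappa .
\]
\end{lemma}

\begin{proof}
The first inclusion is Lemma~\ref{lem:reverse} with $g=1$. Put $C=C_K$ and
$V=RU_\kappa$. The part $C^{>\kappa}$ of degree $>\kappa$ is a dg submodule;
let $\overline C=C/C^{>\kappa}$. By (T3), $T(\overline C,M')$ is a subspace of
$A[1/f]$, and the image of $1_C$ in it is $1$.

\medskip\noindent
{\bf Step (I)}. We show that $1\in T(\overline C,M')$ comes from
$T(\overline C,V)$.

Let $R_{\le i}$ denote the operators of order at most $i$, the $s_j$ having
order zero. Filter $V$ by $V_p=0$ for $p<0$, $V_p=U_p$ for $0\le p\le\kappa$,
and $V_{\kappa+i}=R_{\le i}U_\kappa$ for $i>0$. Choose a filtered free
resolution $P_\bullet\to V$. This means that each $P_i$ is a direct sum,
possibly infinite, of copies of $R$ with shifted order filtration, and that
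the $p$-th steps $P_{\bullet,p}$ form a resolution of $V_p$ for every $p$.
(Take one generator of level $p$ for each element of $V_p$, give the kernel
the induced filtration, and repeat.) Each $P_{i,p}$ is free over $A$.

Formula \eqref{eq:d} defines a double complex $\widetilde W$ and a complex
$W$ with terms
\[
 \widetilde W^{p}_{i}=C^p\otimes_AP_{i,p},\qquad
 W^p=C^p\otimes_AU_p\qquad(0\le p\le\kappa).
\]
The functor $C^p\otimes_A-$ equals $K^p\otimes_\cO-$, and $U_p$ is free over
$\cO$. Hence $\widetilde W^p_\bullet$ is a resolution of $W^p$ for each $p$,
and the augmentation $\widetilde W\to W$ is a quasi-isomorphism.

As an $\cO$-module, $W^p$ is a direct sum of copies of $K^p$, so it has no
$f$-torsion. Since $U_p[1/f]=M'$, the complex $W$ embeds into
$W[1/f]=\overline C\otimes_AM'$. The element
$F^{s+1}\otimes F^{-s-1}\in W^0$ has image $1$, and so it is a cocycle. Lift
it to a cocycle of $\widetilde W$ of total degree $0$, and map the lift to
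$\overline C\otimes_AP_\bullet$. We obtain a class in $T(\overline C,V)$ whose
image in $T(\overline C,M')$ is $1$.

\medskip\noindent
{\bf Step (II)}. Embed $M'/V$ into an injective $R$-module $I$, and let
$\psi:M'\to I$ be the resulting map. Its kernel is $V$, so it suffices to show
that $\psi$ kills $C$.

By Step (I), the image of $\psi_*(1_C)$ in $T(\overline C,I)$ is zero. By
(T1), $\psi_*(1_C)$ comes from $T(C^{>\kappa},I)$. Now $I$ is injective over
$\cO$, because $\Hom_\cO(-,I)=\Hom_R(R\otimes_\cO-,I)$ is exact. Computing
with a resolution of $K^p$ by finitely generated free $\cO$-modules, we find
\[
 \Tor^A_p(C^p,I)=\Tor^\cO_p(K^p,I)\cong
 \Hom_\cO\bigl(\Ext^p_\cO(K^p,\cO),\,I\bigr).
\]
This vanishes for $p>\kappa$, by the definition of $\kappa$. Hence
$T(C^{>\kappa},I)=0$ by (T2), and $\psi_*(1_C)=0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:several}}
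\label{sec:proof}

Let $e$ be as in Lemma~\ref{lem:lower}, and put $m=e+\kappa+2$. For
$b\in B_F$, the polynomial
\[
 g(s)=b(s)\,b(s+1)\cdots b(s+m-1)
\]
satisfies $gN_0\subset N_m$. Lemma~\ref{lem:lower} gives
$F^{-s-\kappa-2}\in N_m^\vee$. By Lemmas~\ref{lem:reverse}
and~\ref{lem:upper}, we conclude that
\begin{equation}\label{eq:key}
 g(s)\,F^{-s-\kappa-2}\in N_0^\vee\subset R\,U_\kappa
\end{equation}
for every sequence $(U_p)$ allowed in Lemma~\ref{lem:upper}. The two theorems
correspond to two choices of this sequence.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $l=1$ and $b=b_f$. By \eqref{eq:y} we have
\begin{equation}\label{eq:U}
 U_p:=Ay_0+\cdots+Ay_p=\cO y_0\oplus\cdots\oplus\cO y_{p-1}\oplus Ay_p ,
\end{equation}
the sum being direct because $[s+1]_j$ has degree $j$. So $U_p$ is free over
$\cO$. Also $y_0=f^{-s-1}$, and $\partial_iU_p\subset U_{p+1}$ by
\eqref{eq:y}. Thus \eqref{eq:key} holds for this sequence. Its left-hand side
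is $q\,y_{\kappa+1}$, where
\[
 q(s)=\prod_{i=\kappa+2}^{m}(s+i)\cdot\prod_{j=0}^{m-1}\tb_f(s+j).
\]
By Lemma~\ref{lem:reduced}, $\tb_f(-s-\kappa-2)$ divides $q(s)$. By
Lemma~\ref{lem:negative}, the roots of $\tb_f(-s-\kappa-2)$ are greater than
$-\kappa-2$, whereas those of $s+i$ and $\tb_f(s+j)$ with $i,j\ge\kappa+2$ are
at most $-\kappa-2$. These factors can therefore be dropped from $q$, and the
theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Take $U_p=A\,F^{-s-1-p}$. Then \eqref{eq:key} reads
$g(s)F^{-s-\kappa-2}\in R\,F^{-s-\kappa-1}$. Substituting $-s-\kappa-2$ for
$s$, we get $g(-s-\kappa-2)\in B_F$, which is (1).

If none of the $m$ points $-a-\kappa-2+j$ lies in $Z(B_F)$, then a suitable
$b\in B_F$ vanishes at none of them, and (1) shows that $a\notin Z(B_F)$. This
proves (2).

A hyperplane is irreducible, so in (2) a single $j$ serves for all the points
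of a hyperplane contained in $Z(B_F)$. This gives the first part of (3), with
$\nu=\kappa+2-j$. Both $\gamma$ and $\nu|L|-\gamma$ are positive by
Lemma~\ref{lem:negative}, which gives the second part.
\end{proof}

\section{Proof of Theorem~\ref{thm:sym}}\label{sec:sym}

We work under the hypotheses of the theorem, and put $K=K_D$, $C=C_K$ and
$\kappa=c-2$. The aim is to improve the lower bound of Lemma~\ref{lem:lower}
to $y_\kappa\in N_0^\vee$. The graded complex in the next proof is the
approximation complex of Herzog, Simis and Vasconcelos~\cite{HSV}. Similar
acyclicity arguments for logarithmic forms are due to Walther~\cite{Wa} and
Bath~\cite{Ba1}.

\begin{lemma}\label{lem:equal}
$C^\vee=N_0^\vee$.
\end{lemma}

\begin{proof}
It is enough to show that
\begin{equation}\label{eq:qis}
 C\otimes_AR\longrightarrow\DR(N_0)\otimes_AR
\end{equation}
is a quasi-isomorphism, for then $T(C,P)\to T(\DR(N_0),P)$ is bijective for
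every $P$.

Filter $R$ by giving order $1$ to $s$ as well as to the $\partial_i$. The
graded ring is $S=\cO[s,\xi_1,\dots,\xi_n]$. The graded complex of
$C\otimes_AR=K\otimes_\cO R$ is $K\otimes_\cO S$, with differential
\[
 \Bigl(s\,\frac{df}{f}+\sum_i\xi_i\,dx_i\Bigr)\wedge{}.
\]
We have $K^n=\Omega^n$, and $K^{n-1}$ consists of the contractions of $dx$
with the logarithmic vector fields $\delta=\sum_ia_i\partial_i$. Hence
$H^n(K\otimes_\cO S)=S/\mathfrak a$, where $\mathfrak a$ is generated by the
elements $\sigma_\delta=(\delta f/f)s+\sum_ia_i\xi_i$. These are exactly the
linear relations among $-f,\partial_1f,\dots,\partial_nf$. By (i),
$S/\mathfrak a$ is the Rees algebra of $J$. So $\mathfrak a$ is a prime ideal
not containing $f$, and inverting $f$ shows that its height is $n$.

Contraction with $\delta$ preserves $K$, and it is a homotopy between
multiplication by $\sigma_\delta$ and zero. Thus $\mathfrak a$ annihilates the
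cohomology of $K\otimes_\cO S$. Suppose that
$\bigoplus_{p<n}H^p(K\otimes_\cO S)$ is non-zero, and let $\mathfrak p$ be a
minimal prime of its support. Then $\mathfrak p\supset\mathfrak a$, so the
regular local ring $S_{\mathfrak p}$ has dimension at least $n$. By (ii) and
the Auslander--Buchsbaum formula, $K^p\otimes_\cO S_{\mathfrak p}$ has depth
at least $n-p$. Now the acyclicity lemma of Peskine and Szpiro~\cite{PS} says
that a complex $0\to Y_n\to\cdots\to Y_0$ of finite modules over a Noetherian
local ring, with $\operatorname{depth}Y_i\ge i$ and with $H_i$ of finite
length for $i>0$, has $H_i=0$ for $i>0$. Applied to
$Y_i=K^{n-i}\otimes_\cO S_{\mathfrak p}$, it gives a contradiction.

It follows that $C\otimes_AR$ is exact in degrees $<n$, and that the graded
module of $H^n(C\otimes_AR)$ is $S/\mathfrak a$. In particular right
multiplication by $f$ is injective on $H^n(C\otimes_AR)$. We saw in the proof
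of Lemma~\ref{lem:lower} that the target of \eqref{eq:qis} is exact in degrees
$<n$, with $H^n$ generated by $f^sdx\otimes1$. So \eqref{eq:qis} is surjective
on $H^n$. It becomes an isomorphism of complexes after the flat extension
$-\otimes_RR[1/f]$, since $C[1/f]=\DR(N_0)[1/f]$. Hence its kernel on $H^n$ is
$f$-torsion, and therefore zero.
\end{proof}

\begin{lemma}\label{lem:ykappa}
$y_\kappa\in C^\vee$.
\end{lemma}

\begin{proof}
Take the free graded $\Omega^\bullet[s]$-module on generators $u_j$ of degree
$0$ and $v_j$ of degree $1$, for $j\ge0$. Put $u_{-1}=v_{-1}=0$, and define $d$
by the Leibniz rule and
\[
 du_j=(s+j+1)v_j+df\wedge u_{j-1}-fv_{j-1},\qquad dv_j=df\wedge v_{j-1}.
\]
A direct computation gives $d^2=0$. Give weight $p+j$ to $\Omega^p[s]u_j$, and
weight $p+j+1$ to $\Omega^p[s]v_j$. The elements of weight $>\kappa$ span a
submodule stable under $d$. The quotient $C'$ is a dg module whose terms are
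free over $A$. There is a morphism of dg modules
\[
 \varepsilon:C'\longrightarrow\overline C=C/C^{>\kappa},\qquad
 u_0\mapsto f^{s+1},\quad v_0\mapsto f^sdf,\quad u_j,v_j\mapsto0\ \ (j\ge1).
\]

We claim that $\varepsilon$ induces an isomorphism
$T(C',P)\cong T(\overline C,P)$ for every $P$. Filter $C'\otimes_AP_\bullet$
by weight, and $\overline C\otimes_AP_\bullet$ by the degree in $\overline C$.
For $0\le j\le w\le\kappa$, identify $(\alpha,\beta)\in\Lambda^{w-j}[s]$ with
$\alpha u_j+(-1)^{w-j}\beta v_j$. The part of $d$ which preserves the weight
$w$ is then the Koszul differential \eqref{eq:koszul}, and the second term of
\eqref{eq:d} raises the weight. Thus the map induced by $\varepsilon$ on the
$w$-th graded piece is obtained by tensoring
\[
 \bigl(\Lambda^0[s]\to\cdots\to\Lambda^w[s]\bigr)\longrightarrow K^w[s]
\]
with $P_\bullet$ over $A$. It is a quasi-isomorphism by
Lemma~\ref{lem:koszul}\,(1), and the claim follows.

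By (T3), $T(C',P)$ is contained in $\bigoplus_{j=0}^\kappa u_j\otimes P$. Put
$z=\sum_{j=0}^\kappa u_j\otimes y_j\in C'\otimes_AM'$. Then
\[
 dz=\sum_{j<\kappa}\Bigl(v_j\otimes\bigl((s+j+1)y_j-fy_{j+1}\bigr)
 +\sum_i(dx_i\wedge u_j)\otimes
 \bigl(\partial_iy_j+(\partial_if)y_{j+1}\bigr)\Bigr),
\]
which is zero by \eqref{eq:y}. Moreover $\varepsilon(z)=1$. If $\psi:M'\to P$
kills $C$, the claim shows that $\psi_*(z)=0$. In particular
$\psi(y_\kappa)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
By Lemmas~\ref{lem:equal} and~\ref{lem:ykappa}, $y_\kappa\in N_0^\vee$. By
\eqref{eq:shift}, $[s+2]_\kappa f^{-s-\kappa-2}\in N_1^\vee$. Since
$b_fN_0\subset N_1$, Lemmas~\ref{lem:reverse} and~\ref{lem:upper}, with the
sequence \eqref{eq:U}, give
\[
 \tb_f(s)\,y_{\kappa+1}=b_f(s)\,[s+2]_\kappa f^{-s-\kappa-2}
 \in N_0^\vee\subset Ry_0+\cdots+Ry_\kappa .
\]
By Lemma~\ref{lem:reduced}, $\tb_f(-s-c)$ divides $\tb_f(s)$. The two
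polynomials have the same degree, and their leading coefficients are $\pm1$.
\end{proof}

\section{The logarithmic de Rham complex}\label{sec:derham}

In this last section $D$ is a free divisor in an $n$-dimensional complex
manifold $X$, and $j:U=X\setminus D\to X$ is the inclusion. The logarithmic
comparison theorem is said to hold if the natural morphism
\[
 \rho:\Omega_X^\bullet(\log D)\longrightarrow\mathbf Rj_*\C_U
\]
is an isomorphism in the derived category of sheaves of vector spaces. It
holds when $D$ is locally quasi-homogeneous \cite{CNM}, and it fails for every
plane curve which is not \cite{CMNC}. We show that it can only fail through a
superfluous direct summand. The argument is dual to the one by which Bloom and
Herrera~\cite{BH} split the constant sheaf off the de Rham complex of an
analytic space.

\begin{theorem}\label{thm:split}
For every free divisor, $\rho$ has a right inverse in the derived category. In
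particular, if $X$ is Stein, every class in $H^p(U,\C)$ is represented by a
closed logarithmic $p$-form on $X$.
\end{theorem}

\begin{proof}
Put $\mathcal K_X^p=\Omega_X^p(\log D)(-D)\subset\Omega^p_X$. As $D$ is free,
these sheaves are locally free, and the wedge product
$\Omega_X^p(\log D)\otimes\mathcal K_X^{n-p}\to\Omega_X^n$ is a perfect
pairing. Let $\mathcal A_X^{0,q}$ be the sheaf of smooth $(0,q)$-forms. The
sheaves $\mathcal K_X^p\otimes_{\cO_X}\mathcal A_X^{0,q}$ form a double
subcomplex of the smooth forms on $X$. Let $\mathcal T_X^{p,q}$ be the sheaf
of continuous linear functionals on the compactly supported sections of
$\mathcal K_X^{n-p}\otimes\mathcal A_X^{0,n-q}$, topologized as smooth
sections of a vector bundle. We give $\mathcal T_X$ the transposed
differentials, with the signs usual for currents.

By the perfect pairing, $\mathcal T_X^{p,\bullet}$ is the Dolbeault complex of
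currents with values in the vector bundle $\Omega^p_X(\log D)$, so it is a
fine resolution of that sheaf. A logarithmic form $\eta$ corresponds to the
functional $\phi\mapsto\int\eta\wedge\phi$. This correspondence commutes with
$d$ by Stokes' theorem, because $\eta\wedge\phi$ is smooth on $X$ for every
test form $\phi$ as above. Hence $\Omega_X^\bullet(\log D)\to\mathcal T_X$ is
a quasi-isomorphism onto a complex of fine sheaves.

By resolution of singularities there is a proper map $\pi:Y\to X$ from a
complex manifold, which is an isomorphism over $U$, such that
$D'=\pi^{-1}(D)_{\rm red}$ is a divisor with normal crossings. Define
$\mathcal K_Y$ and $\mathcal T_Y$ using $D'$. We claim that $\pi^*$ maps
$\mathcal K_X$ into $\mathcal K_Y$. Indeed, if $\omega$ is a local section of
$\mathcal K_X$, then $\omega$ and $(dh/h)\wedge\omega$ are holomorphic. Near a
point of $D'$, write $h\circ\pi=z_1^{a_1}\cdots z_r^{a_r}$ in suitable
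coordinates, with all $a_i>0$. Then $\sum_ia_i(dz_i/z_i)\wedge\pi^*\omega$ is
holomorphic. The $i$-th summand can have a pole only along $z_i=0$, so each
summand is holomorphic. This proves the claim.

Since $\pi$ is proper, $\pi^*$ is a continuous map on test forms, and it
commutes with $d$. Its transpose is a morphism of complexes
$\pi_*\mathcal T_Y\to\mathcal T_X$, equal to the identity over $U$. By the
comparison theorem for normal crossings \cite[3.1.8]{De},
\[
 \pi_*\mathcal T_Y\cong\mathbf R\pi_*\Omega_Y^\bullet(\log D')
 \cong\mathbf Rj_*\C_U .
\]
We obtain $\sigma:\mathbf Rj_*\C_U\to\Omega_X^\bullet(\log D)$ such that
$\rho\sigma$ restricts to the identity on $U$. By adjunction, an endomorphism
of $\mathbf Rj_*\C_U$ is determined by its restriction to $U$. Hence
$\rho\sigma$ is the identity.

When $X$ is Stein, the hypercohomology of $\Omega_X^\bullet(\log D)$ is the
cohomology of its complex of global sections. The last assertion follows.
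\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} D.~Barlet, On the Brieskorn $(a,b)$-module of an hypersurface
singularity, arXiv:math/0601210.

\bibitem{Ba1} D.~Bath, Combinatorially determined zeroes of Bernstein--Sato
ideals for tame and free arrangements, \emph{J. Singul.} {\bf 20} (2020),
165--204.

\bibitem{Ba2} D.~Bath, Bernstein--Sato polynomials of locally
quasi-homogeneous divisors in $\C^3$, arXiv:2402.08342.

\bibitem{BH} T.~Bloom and M.~Herrera, De Rham cohomology of an analytic space,
\emph{Invent. Math.} {\bf 7} (1969), 275--296.

\bibitem{CMNC} F.~J.~Calder\'on Moreno, D.~Mond, L.~Narv\'aez Macarro and
F.~J.~Castro-Jim\'enez, Logarithmic cohomology of the complement of a plane
curve, \emph{Comment. Math. Helv.} {\bf 77} (2002), 24--38.

\bibitem{CN} F.~J.~Calder\'on Moreno and L.~Narv\'aez Macarro, Dualit\'e et
comparaison pour les complexes de de Rham logarithmiques par rapport aux
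diviseurs libres, \emph{Ann. Inst. Fourier} {\bf 55} (2005), 47--75.

\bibitem{CNM} F.~J.~Castro-Jim\'enez, L.~Narv\'aez Macarro and D.~Mond,
Cohomology of the complement of a free divisor, \emph{Trans. Amer. Math. Soc.}
{\bf 348} (1996), 3037--3049.

\bibitem{CU1} F.~J.~Castro-Jim\'enez and J.~M.~Ucha-Enr\'{\i}quez, Free
divisors and duality for $\cD$-modules, \emph{Proc. Steklov Inst. Math.}
{\bf 238} (2002), 88--96.

\bibitem{CU2} F.~J.~Castro-Jim\'enez and J.~M.~Ucha-Enr\'{\i}quez, Testing the
logarithmic comparison theorem for free divisors, \emph{Experiment. Math.}
{\bf 13} (2004), 441--449.

\bibitem{De} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES}
{\bf 40} (1971), 5--57.

\bibitem{dV} A.~del Valle Rodr\'{\i}guez, On strong Euler-homogeneity and
Saito-holonomicity for complex hypersurfaces. Applications to a conjecture on
free divisors, arXiv:2504.21829.

\bibitem{GS} M.~Granger and M.~Schulze, On the symmetry of $b$-functions of
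linear free divisors, \emph{Publ. Res. Inst. Math. Sci.} {\bf 46} (2010),
479--506.

\bibitem{GX} W.~Guo and F.~Xiang, Bounds for codimension-one components of
zero loci of Bernstein--Sato ideals, arXiv:2609.19869.

\bibitem{Gy} A.~Gyoja, Bernstein--Sato's polynomial for several analytic
functions, \emph{J. Math. Kyoto Univ.} {\bf 33} (1993), 399--411.

\bibitem{HSV} J.~Herzog, A.~Simis and W.~V.~Vasconcelos, Approximation
complexes of blowing-up rings, \emph{J. Algebra} {\bf 74} (1982), 466--493.

\bibitem{Hu} C.~Huneke, Linkage and the Koszul homology of ideals,
\emph{Amer. J. Math.} {\bf 104} (1982), 1043--1062.

\bibitem{Ka} M.~Kashiwara, $B$-functions and holonomic systems,
\emph{Invent. Math.} {\bf 38} (1976), 33--53.

\bibitem{Lo} E.~Looijenga, \emph{Isolated Singular Points on Complete
Intersections}, London Math. Soc. Lecture Note Ser. {\bf 77}, Cambridge Univ.
Press, 1984.

\bibitem{Ma} P.~Maisonobe, L'id\'eal de Bernstein d'un arrangement libre
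d'hyperplans lin\'eaires, arXiv:1610.03356.

\bibitem{Na} L.~Narv\'aez Macarro, A duality approach to the symmetry of
Bernstein--Sato polynomials of free divisors, \emph{Adv. Math.} {\bf 281}
(2015), 1242--1273.

\bibitem{PS} C.~Peskine and L.~Szpiro, Dimension projective finie et
cohomologie locale, \emph{Publ. Math. IH\'ES} {\bf 42} (1973), 47--119.

\bibitem{Sab} C.~Sabbah, Proximit\'e \'evanescente II, \emph{Compositio Math.}
{\bf 64} (1987), 213--241.

\bibitem{KS} K.~Saito, Theory of logarithmic differential forms and
logarithmic vector fields, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}
{\bf 27} (1980), 265--291.

\bibitem{MS} M.~Saito, On microlocal $b$-function, \emph{Bull. Soc. Math.
France} {\bf 122} (1994), 163--184.

\bibitem{To} T.~Torrelli, Logarithmic comparison theorem and $\cD$-modules: an
overview, arXiv:math/0510430.

\bibitem{Wa} U.~Walther, The Jacobian module, the Milnor fiber, and the
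$D$-module generated by $f^s$, \emph{Invent. Math.} {\bf 207} (2017),
1239--1287.

\bibitem{Ya} T.~Yano, On the theory of $b$-functions, \emph{Publ. Res. Inst.
Math. Sci.} {\bf 14} (1978), 111--202.

\end{thebibliography}

\end{document}
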